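\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\mD}{{\mathcal D}}
\newcommand{\mK}{{\mathcal K}}
\newcommand{\mM}{{\mathcal M}}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\dx}{\,\mathrm{d}x}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{Regularity of minimisers in plane incompressible elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

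\begin{abstract}
This paper settles the interior regularity problem for energy minimisers of homogeneous, isotropic, incompressible elastic materials in two dimensions, under uniform ellipticity and growth conditions on the response in simple shear. The neo-Hookean energy and a large family of Ogden energies are included. Every minimiser is shown to be smooth, and to satisfy the equilibrium equations with a smooth pressure, away from its branch points, which are isolated. In particular a minimiser that is one-to-one almost everywhere is a smooth diffeomorphism. No bound on the deformation gradient or the pressure is assumed.

The proof shares two features with the image comparison model of Ball and Horner. An intensity mismatch term is used to single out an arbitrary minimiser and approximate it by smooth diffeomorphisms. The symmetry of the energy under interchange of the two configurations relates a pair of scalar stresses, one of which is estimated in the reference configuration and the other in the deformed configuration.
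\end{abstract}

\section{Introduction}
This paper is concerned with the smoothness of maps $y:\om\to\R^2$, $\om\subset\R^2$ open, that minimise
\begin{equation}\label{energy}
I(y)=\int_\om W(Dy(x))\dx\quad\text{subject to}\quad \det Dy=1\text{ a.e.}
\end{equation}
Here $W:SL(2)\to[0,\infty)$ is frame-indifferent and isotropic, and $SL(2)$ consists of the elements of $M^{2\times2}$, the real $2\times 2$ matrices, with determinant one. The basic example is the neo-Hookean energy $W(A)=\frac12|A|^2-1$, for which one is minimising the Dirichlet integral among area-preserving maps. Minimisers exist by the theory of Ball \cite{ball77}. Whether they are smooth, and whether they satisfy the equilibrium equations, are old questions of elastostatics (see \cite{ball02}). We answer both for \eqref{energy}.

The results on \eqref{energy} that we know of in the literature assume more of the minimiser than finite energy. Bauman, Owen \& Phillips \cite{bop92} obtain maximum principles and a priori estimates for regular neo-Hookean equilibria, following their work \cite{bop91} on the compressible case. Evans \& Gariepy \cite{eg} prove partial regularity for Lipschitz minimisers satisfying a nondegeneracy condition. Chaudhuri \& Karakhanyan \cite{ck} construct a pressure under additional integrability hypotheses, and Karakhanyan \cite{kar} gives sufficient conditions for regularity. For unconstrained planar problems, Guerra \& Tione develop a regularity theory for conformally invariant polyconvex energies \cite{gt1}, but also show that strong polyconvexity by itself permits singular minimisers \cite{gt2}.

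We borrow the form of a penalisation term from the paper of Ball \& Horner \cite{bh} on image comparison, in which incompressibility is not considered. They add to the elastic energy a term measuring the mismatch between intensities $c_1(x)$ and $c_2(y(x))$. When the images are related by a transformation that minimises the elastic part, this term distinguishes that transformation from the other minimisers. We use this in reverse: given a map, we manufacture images that are almost related by it. (A comparable use of penalisation is made in \cite{cl}.) Ball \& Horner also ask that the energy be unchanged when the two domains are interchanged and $y$ is replaced by $y^{-1}$, and they pass freely between the two domains. For \eqref{energy} this symmetry is automatic, and it relates the two stresses that we estimate.

The hypotheses and the main result (Theorem \ref{main}) are stated in Section \ref{model}. In Section \ref{identity} we find an expression, quadratic in $D^2y$, that is a divergence for every map and is positive for equilibria. Section \ref{criteria} contains two regularity criteria. The first (Proposition \ref{tame}) uses an image term to turn such an expression into smoothness of all minimisers of a uniformly elliptic functional. In Section \ref{approx} we replace the constraint by a penalty, add a second image term, and obtain solutions that are diffeomorphisms. These are estimated in terms of the energy alone in Section \ref{two}, and the theorem is proved in Section \ref{conclusion}. Section \ref{remarks} contains some remarks on branch points and boundary conditions.

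\section{Plane incompressible elasticity}\label{model}
\subsection{Problem formulation and hypotheses}
A frame-indifferent isotropic function on $SL(2)$ has the form
$$W(A)=\varphi(\gamma),\qquad \gamma=(|A|^2-2)^{1/2},$$
where $\gamma$ is the difference of the principal stretches. Thus $\varphi(\gamma)$ is the energy of a simple shear of amount $\gamma$. We assume that there are positive constants $\mu_0,k_0,k_1$ such that\smallskip

\noindent(H1) ({\it Smoothness}) $\varphi\in C^\infty(\R)$ is even and $\varphi(0)=0$,\smallskip

\noindent(H2) ({\it Coercivity}) $\varphi'(\gamma)\geq\mu_0\gamma$ for $\gamma>0$,\smallskip

\noindent(H3) ({\it Ellipticity}) $k_0\leq\gamma\varphi''(\gamma)/\varphi'(\gamma)\leq k_1$ for $\gamma>0$.\smallskip

\noindent On bounded sets (H2) and (H3) say only that $\varphi''>0$. The hypotheses hold for the Ogden energies $\sum_{i=1}^N a_i(\lambda_1^{\alpha_i}+\lambda_2^{\alpha_i}-2)$, where $\lambda_1,\lambda_2$ are the principal stretches, if $a_i>0$, $\alpha_i\geq1$ and $\max_i\alpha_i\geq2$.

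A map $y\in W^{1,2}_{\rm loc}(\om,\R^2)$ with $\det Dy=1$ a.e.\ and $W(Dy)\in L^1_{\rm loc}(\om)$ is called a {\it local minimiser} if $\int_UW(Dy)\dx\leq\int_UW(D\tilde y)\dx$ whenever $U\Subset\om$ is open, $\tilde y-y\in W^{1,2}_0(U,\R^2)$ and $\det D\tilde y=1$ a.e.

We need two known facts. By Vodop'yanov \& Gol'dstein (see \cite{fg}), a map $y\in W^{1,2}(B(x,\rho_0),\R^2)$ with $\det Dy>0$ a.e.\ is continuous, and
\begin{equation}\label{modulus}
\big(\osc_{B(x,\rho)}y\big)^2\leq\frac{C}{\log(\rho_0/\rho)}\int_{B(x,\rho_0)}|Dy|^2\dx,\qquad 0<\rho<\rho_0.
\end{equation}
By Iwaniec \& \v Sver\'ak \cite{is}, if in addition $|Dy|^2/\det Dy$ is integrable, then locally $y$ is a homeomorphism with $W^{1,2}$ inverse followed by a nonconstant holomorphic function. Hence a local minimiser is an open map, and its {\it branch set} ${\mathcal B}_y$, the set of points near which it is not injective, has no accumulation point in $\om$.

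\subsection{Regularity theorem}
\begin{theorem}\label{main}
Let {\rm (H1)--(H3)} hold and let $y$ be a local minimiser. Then $y\in C^\infty(\om\setminus{\mathcal B}_y,\R^2)$, and there is $p\in C^\infty(\om\setminus{\mathcal B}_y)$ such that
\begin{equation}\label{EL}
\Div\Big(\frac{\varphi'(\gamma)}{\gamma}(Dy-\cof Dy)+p\cof Dy\Big)=0\quad\text{in }\om\setminus{\mathcal B}_y.
\end{equation}
If $y$ is one-to-one a.e., then it is a $C^\infty$ diffeomorphism of $\om$ onto $y(\om)$.
\end{theorem}

Unlike in \cite{eg}, no Lipschitz or nondegeneracy hypothesis is made. The singular set is moreover identified exactly, since by the inverse function theorem $y$ cannot be $C^1$ near a branch point.

\begin{corollary}\label{dirichlet}
Let {\rm (H1)--(H3)} hold, let $\om$ be bounded, and let $y_0\in W^{1,2}(\om,\R^2)$ be one-to-one a.e., with $\det Dy_0=1$ a.e.\ and $I(y_0)<\infty$. Then \eqref{energy} has a minimiser in $y_0+W^{1,2}_0(\om,\R^2)$, and every minimiser is a $C^\infty$ diffeomorphism of $\om$ onto its image.
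\end{corollary}
\begin{proof}
On $SL(2)$ we have $\gamma=|A-\cof A|/\sqrt2$, so $W$ is the restriction of a convex function. The constraint is weakly closed in $W^{1,2}$, and existence follows. For $f\in C_0^\infty(\R^2)$ the integral $\int_\om f(y)\det Dy\dx$ is constant on $y_0+W^{1,2}_0$. By the area formula a minimiser therefore has the same multiplicity function as $y_0$ a.e., and Theorem \ref{main} applies.
\end{proof}

\section{A divergence identity}\label{identity}
\subsection{Kinematics}
Identify $\R^2$ with $\mathbb C$. For a smooth map $y$ write $A=Dy$, let $u=\partial y$, $v=\bar\partial y$ be its complex derivatives, and set
$$s=|u|^2,\quad r=|v|^2,\quad e=s+r=\tfrac12|A|^2,\quad J=s-r=\det A,\quad M=(\cof A)^T\cof A.$$
Note that $A^TA+M=2e\1$, and that $\gamma^2=4r$ if $J=1$. When $J>0$ we write $\nabla_y=J^{-1}(\cof A)\nabla$ for the gradient in the deformed configuration. With $(w_1,w_2)^\perp=(w_2,-w_1)$, define
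$$P=4\big({\rm Im}\,\bar u\nabla u\big)^\perp,\qquad S=-4\big({\rm Im}\,\bar v\nabla v\big)^\perp.$$
The fields $P/s$ and $S/r$ are divergence free where they are defined, and
\begin{equation}\label{polar}
|D^2y|^2=2|\nabla u|^2+2|\nabla v|^2=\frac{4|\nabla s|^2+|P|^2}{8s}+\frac{4|\nabla r|^2+|S|^2}{8r}.
\end{equation}
We also have
\begin{gather}
\tfrac12(P+S)=\nabla e-A^T\Delta y,\qquad \tfrac12(P-S)=\nabla J-(\cof A)^T\Delta y,\label{PS}\\
\tfrac12\Div(P+S)=|D^2y|^2-|\Delta y|^2,\qquad \tfrac12\Div(P-S)=4(|\partial u|^2-|\bar\partial v|^2).\label{divPS}
\end{gather}
To check \eqref{PS}, represent a vector $w$ by $\frac12(w_1-iw_2)$ and use $\Delta y=4\bar\partial u=4\partial v$. Then $P$, $S$ and $A^T\Delta y$ are represented by $2\partial s-u\overline{\Delta y}$, $2\partial r-\bar v\Delta y$ and $\frac12(u\overline{\Delta y}+\bar v\Delta y)$, and passing from $A$ to $\cof A$ changes the sign of $v$. For \eqref{divPS} use $\Div P=8\det Du$ and $\Div S=-8\det Dv$.

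Given scalar fields $m_1,m_2$ we put
\begin{equation}\label{flux}
\begin{gathered}
z_\pm=m_1\pm m_2,\qquad V_\pm=\frac12\Big(\frac Ps\pm\frac Sr\Big),\qquad X=m_1\frac Ps+m_2\frac Sr,\\
Q=\Div X=\nabla m_1\cdot\frac Ps+\nabla m_2\cdot\frac Sr=\nabla z_+\cdot V_++\nabla z_-\cdot V_-.
\end{gathered}
\end{equation}
The flux of $X$ through a closed curve is the integral along it of
\begin{equation}\label{alpha}
\alpha=4m_1\,{\rm d}\arg u-4m_2\,{\rm d}\arg v.
\end{equation}
If $m_1/s$ and $m_2/r$ are smooth functions of $A$, then $\alpha$ is a smooth 1-form on $M^{2\times2}$ and $Q={\rm d}\alpha(\partial_1A,\partial_2A)$ is a quadratic form in $D^2y$. It is a second order null Lagrangian \cite{bco}. We choose $m_1,m_2$ so that $Q$ is positive for equilibria, in the manner of a symplectic form taming an elliptic system \cite{gromov}.

More precisely, we need the following inequalities, in which $\mu\geq\mu_0$ is the shear modulus, $\omega=\mu e$, and for the moment $\mD=Q$:
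\begin{gather}
|\nabla z_+|^2\leq C\omega\mD,\qquad \frac{|AP|}{s}+\frac{r|AV_+|}{e}\leq C\mD^{1/2},\label{I1}\\
|\nabla_yz_-|^2\leq C\omega\mD,\qquad \mu|D^2y|^2\leq Ce\mD,\label{I2}\\
r\nabla z_+\cdot V_+\geq\frac{cr}{\omega}|\nabla z_+|^2-Ce^{3/4}\mD,\qquad
r\nabla z_-\cdot V_-\geq\frac{cr}{\omega}|\nabla_yz_-|^2-Ce^{3/4}\mD.\label{I3}
\end{gather}
Here and below $c,C$ are positive constants, and $f\simeq g$ means $cg\leq f\leq Cg$.

\subsection{Incompressible materials}
Regard $\mu=\varphi'(\gamma)/\gamma$ as a function of $r=\gamma^2/4$. It is smooth on $[0,\infty)$, $W=2\int_0^r\mu$, and (H3) says that $k:=1+2r\mu_r/\mu$ lies in $[k_0,k_1]$. Since $\Div\cof A=0$, equation \eqref{EL} reads
\begin{equation}\label{ELa}
\mu\Delta y+\frac{\mu(k-1)}{2r}(A-\cof A)\nabla r+(\cof A)\nabla p=0.
\end{equation}
The next lemma is a statement about derivatives at a single point. The principal case is $J=\nu=1$, $d_1=d_2=0$, and the extra freedom will be used for cutting off.

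\begin{lemma}\label{incomp}
There are $s_0,c,C$, depending only on $\mu_0,k_0,k_1$, with the following property. Suppose that at some point $r>0$, $\frac12\leq J\leq2$, $\nabla J=0$, that \eqref{ELa} holds with numbers $\mu\geq\mu_0$, $k\in[k_0,k_1]$, and that
\begin{equation}\label{gradm}
\nabla m_1=J\nabla p+\mu(k+d_1)\nabla r,\qquad \nabla m_2=\mu(k+\nu J/s+d_2)\nabla r,
\end{equation}
where $0\leq1-\nu\leq\min(1,k)$, $|d_i|\leq s^{-3/4}$, and $d_i=0$ if $s\leq s_0$. Then \eqref{I1}--\eqref{I3} hold at that point with $\mD=Q$.
\end{lemma}
\begin{proof}
Rotate the axes in both configurations so that $A$ is diagonal and positive. Each quantity splits into contributions from the two principal directions. Fix one of them, denote differentiation along it by a prime, and let $P,S,V_\pm$ stand for the corresponding components. Put $a=\sqrt s$ and $b=\pm\sqrt r$, with the sign for which the stretch in this direction is $\lambda=a+b$. Let
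$$\beta=\frac ba,\qquad \xi=kb'+\frac{(a-b)p'}{2\mu},\qquad q=(1+\beta)\xi^2+(1-\beta)b'^2.$$
Then $1-\beta^2=J/a^2$ and $a'=\beta b'$. By \eqref{ELa} the relevant component of $\Delta y$ is $2(b'-\xi)$, so that \eqref{PS} and \eqref{gradm} give
\begin{gather*}
P=4a\big(\xi-(1-\beta)b'\big),\qquad S=4b\xi,\\
m_1'=2\mu a\big((1+\beta)\xi-kb'+d_1\beta b'\big),\qquad m_2'=2\mu b\big(k+\nu(1-\beta^2)+d_2\big)b'.
\end{gather*}
The contribution to $Q$ is therefore
$$8\mu\Big[(1+\beta)\xi^2+k(1-\beta)b'^2-(1-\nu)(1-\beta^2)\xi b'+d_1\beta b'\big(\xi-(1-\beta)b'\big)+d_2\xi b'\Big].$$
As $1-\nu\leq\sqrt k$, the third term is in modulus at most half the sum of the first two. As $|\xi b'|\leq aq$, the last two are $O(a^{-1/2}q)$. So for large $s_0$ the contribution is $\simeq\mu q$. By \eqref{polar} the contribution to $|D^2y|^2$ is $\simeq\xi^2+b'^2\leq Ca^2q$, which gives the second inequality of \eqref{I2}.

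For bounded $a$ we have $q\simeq\xi^2+b'^2$, and the other inequalities are immediate. For large $a$ we use
\begin{align*}
z_+'&=2\mu a\big[(1+\beta)\xi-k(1-\beta)b'+O(a^{-3/2})b'\big],& V_+&=\tfrac2b\big[(1+\beta)\xi-\beta(1-\beta)b'\big],\\
z_-'&=2\mu a\big[(1+\beta)(\xi-kb')+O(a^{-3/2})b'\big],& V_-&=-\tfrac2b(1-\beta)(\xi+\beta b').
\end{align*}
If $b>0$ then $q\simeq\xi^2+(b'/a)^2$, and if $b<0$ then $q\simeq(\xi/a)^2+b'^2$. Up to errors $O(a^{-1/2}q^{1/2})$ we obtain
$$\begin{array}{c|cccc}
 & z_+'/(\mu a) & aV_+ & z_-'/(\mu a\lambda) & a\lambda V_-\\ \hline
b>0 & 4\xi & 4\xi & -2kb'/a & -2Jb'/a\\
b<0 & -4kb' & -4b' & 2\xi/a & 2J\xi/a
\end{array}$$
All entries are $O(q^{1/2})$. Since $z_-'/\lambda$ is a component of $\nabla_yz_-$ and $P/s=V_++V_-$, this proves \eqref{I1} and \eqref{I2}. In each row the first two entries are comparable positive multiples of each other, as are the last two, and this proves \eqref{I3}.
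\end{proof}

In the principal case $m_1=p+2\mu r-\frac12W$ up to a constant. This is the average of the mean Cauchy stress $p+2\mu r$ and the mean energy-momentum stress $p+2\mu r-W$. Interchanging the configurations reverses the sign of $m_1$ and preserves $m_2$, so it exchanges $z_+$ with $-z_-$. That is why $z_+$ is differentiated with respect to $x$ and $z_-$ with respect to $y$.

\subsection{Compressible neo-Hookean materials}
Outside a compact set of matrices our approximating integrands will have the form $\mu e+h(J)$ with $\mu$ constant. Part (ii) of the next lemma contains the two maximum principles of \cite{bop91}, with a short proof that covers the functions $h$ we need.

\begin{lemma}\label{neo}
Let $\mu\geq\mu_0$ be constant, let $h$ be smooth and convex, and put $g(J)=Jh'(J)-h(J)$, $m_1=\mu s+g(J)$, $m_2=\mu r$. Let $y$ be a smooth solution of $\mu\Delta y+h''(J)(\cof A)\nabla J=0$ with $J>0$.

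{\rm (i)} $Q$ is positive definite on the space of second derivatives allowed by the equation. With $\mD=Q$ and constants depending only on $\mu_0$, \eqref{I1} holds everywhere, and \eqref{I2}, \eqref{I3} hold where $\frac12\leq J\leq2$ and $Jh''(J)\geq\mu$.

{\rm (ii)} $z_+$ is constant near any local maximum, and $J$ is constant near any local minimum.
\end{lemma}
\begin{proof}
Dividing the integrand by $\mu$, we may take $\mu=1$. Let $N=\nabla z_-$ and $\theta=(1+Jh'')^{-1}$, so that $\nabla J=\theta N$. By \eqref{PS},
$$P=\nabla z_++Y,\qquad S=\nabla z_+-Y,\qquad Y:=\big(\theta\1+(1-\theta)J^{-1}M\big)N,$$
and hence
\begin{equation}\label{Vneo}
2srV_+=e\nabla z_+-JY,\qquad 2srV_-=eY-J\nabla z_+.
\end{equation}
Let $\lambda_1\geq\lambda_2$ be the principal stretches. In principal axes $Y_i=t_iN_i$ with $\lambda_2/\lambda_1\leq t_i\leq\lambda_1/\lambda_2$, so that $t_i^{1/2}+t_i^{-1/2}\leq2(s/J)^{1/2}$. Therefore
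$$J|\nabla z_+\cdot(N+Y)|\leq(sJ)^{1/2}(|\nabla z_+|^2+N\cdot Y).$$
Since $e-(sJ)^{1/2}\geq r$, we deduce from \eqref{flux} and \eqref{Vneo} that
\begin{equation}\label{Qneo}
2sQ\geq|\nabla z_+|^2+N\cdot Y.
\end{equation}
This is an algebraic consequence of the equation, and extends to $r=0$ by continuity. Also
\begin{equation}\label{Qneo2}
Q=2(|D^2y|^2-|\Delta y|^2)+(1-\theta)N\cdot P/s.
\end{equation}
If $Q=0$ then $N=0$ by \eqref{Qneo}, so $\Delta y=0$, and $D^2y=0$ by \eqref{Qneo2}.

We have $\lambda_i^2t_i\leq\lambda_i^2+J$, so that $|AY|^2\leq CeN\cdot Y$, and \eqref{I1} follows. If $\frac12\leq J\leq2$ and $\theta\leq\frac12$, then
$$|N|^2+|Y|^2\leq CeN\cdot Y,\qquad |\Delta y|^2\leq|\nabla_yz_-|^2\leq CN\cdot Y,$$
and \eqref{I2}, \eqref{I3} follow from \eqref{Vneo}--\eqref{Qneo2}.

For (ii), \eqref{divPS} shows that $\Delta z_+$ and $\Div Y$ are quadratic forms in $D^2y$. Suppose $\nabla z_+=0$ and $D^2y\neq0$. If $N=0$ then $\Delta z_+=|D^2y|^2>0$. Otherwise $S\neq0$, so $r>0$, and
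$$4\Delta z_+=\frac{2\nabla s\cdot P}s+\frac{2\nabla r\cdot S}r=\Big(\frac{2\theta}s+\frac J{sr}\Big)N\cdot Y>0.$$
Suppose next that $\nabla J=0$ and $D^2y\neq0$. Then $\Delta y=0$ and $s|\partial u|^2=r|\bar\partial v|^2$, so that $\Div Y<0$. By compactness we have locally $\Delta z_+\geq-C|\nabla z_+|^2$ and $\Div((\1+h''M)\nabla J)\leq C|\nabla J|^2$, and the strong maximum principle applies.
\end{proof}

The integrand $e+h(J)$ has unbounded second derivatives. The following modification does not.

\begin{lemma}\label{persp}
Let $h\in C^\infty(\R)$ vanish on $(-\infty,\frac14]$ and be affine on $[3,\infty)$, with $0\leq h''\leq C_0$, and let $g(j)=jh'(j)-h(j)$. For $\delta\geq0$ put
$$\ell=1+\delta e,\quad j=J/\ell,\quad F=e+\ell h(j),\quad \mu=1-\delta g(j),\quad m_1=\mu s+g(j),\quad m_2=\mu r.$$
Then $\alpha$ is smooth and ${\rm d}\alpha$ is bounded on $M^{2\times2}$, and $D^2F$ is bounded if $\delta>0$. There are $\delta_0,c>0$, depending only on $C_0$, such that if $\delta\leq\delta_0$ then
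\begin{equation}\label{Qdelta}
(1+e)Q\geq c\big(\ell|D^2y|^2+|\nabla z_+|^2+|X|^2\big)
\end{equation}
at every point where $\Div DF(Dy)=0$.
\end{lemma}
\begin{proof}
With $p=h'(j)$ we have $DF=\mu A+p\cof A$. The functions $p,g$ are bounded, vanish near $s=0$, and are locally constant unless $\frac14\leq j\leq3$, in which case $|D_Aj|\leq C|A|/\ell$ and $s\geq e/2$. This gives the first assertions. The equation is
$$\mu\Delta y+(\cof A-\delta jA)\nabla p=0.$$
If $j\notin[\frac14,3]$ then $\Delta y=0$, $Q=2\mu|D^2y|^2$, and \eqref{Qdelta} is clear.

Suppose that $j\in[\frac14,3]$ and that $\epsilon:=\ell/e=\delta+e^{-1}$ is small. Then $J=j\epsilon e$ and $s\simeq r\simeq e$. Let $Y_\pm=\frac12\mu(P\pm S)$. From \eqref{PS} and the identity $\mu J=j(1-2\delta g+\delta z_+)$ we find
\begin{gather*}
Y_+=\nabla z_++\delta jM\nabla p,\qquad Y_-=\nabla(\mu J)+M\nabla p,\qquad \nabla z_-=\nabla(\mu J)+j\nabla p,\\
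\nabla(\mu J)=\delta j\nabla z_++(\mu\ell-2\delta j^2h'')\nabla j,\qquad \nabla p=h''\nabla j.
\end{gather*}
Set $\Theta=|\nabla z_+|^2+\ell^2|\nabla j|^2+\ell h''M\nabla j\cdot\nabla j$. Then $|M\nabla p|^2\leq C\Theta/\epsilon$, so that
$$|Y_+-\nabla z_+|^2\leq C\epsilon\Theta,\qquad |\nabla z_-|^2\leq C\Theta,\qquad |Y_-|^2\leq C\Theta/\epsilon.$$
As $\mu\ell-2\delta j^2h''\geq\ell/2$ and $\delta\leq\epsilon$, it follows that
$$2\mu srQ=e(\nabla z_+\cdot Y_++\nabla z_-\cdot Y_-)-J(\nabla z_+\cdot Y_-+\nabla z_-\cdot Y_+)\geq e\big(\tfrac14-C\epsilon^{1/2}\big)\Theta.$$
Thus $eQ\geq c\Theta$. On the other hand $X=2Y_++gP/s$ gives $|X|^2\leq C\Theta$. The vectors $\mu\nabla e=\nabla z_+-(1-\delta e)j\nabla p$ and $\nabla J=\ell\nabla j+\delta j\nabla e$ are $O(\Theta^{1/2})$, so $\ell|D^2y|^2\leq C\Theta$ by \eqref{polar}. This proves \eqref{Qdelta} for small $\delta$ and $e\geq e_0(C_0)$.

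For $e\leq e_0$ the coefficients of $Q$ and of the equation range over a compact set and depend continuously on $\delta$. So \eqref{Qdelta} follows for small $\delta$ from the positive definiteness in Lemma \ref{neo}(i).
\end{proof}

\section{Two regularity criteria}\label{criteria}
We use the following consequence of Schauder theory for Legendre--Hadamard systems (see \cite{giusti}). A $C^{1,\sigma}$ weak solution of the Euler--Lagrange system of a smooth strongly elliptic integrand is smooth. So is a H\"older continuous $W^{1,2}$ solution of a strongly elliptic system $\Div(a(Z)\nabla Z)=0$ with $a$ smooth.

\subsection{Regularity by image comparison}
Call $F\in C^\infty(M^{2\times2})$ {\it $\Lambda$-tame} if\smallskip

\noindent(T1) $|D^2F|\leq\Lambda$, and for each $A_0$ there is $p_0\in[-\Lambda,\Lambda]$ such that
$$F(A_0+B)-F(A_0)-DF(A_0)\cdot B-p_0\det B\geq\Lambda^{-1}|B|^2\quad\text{for all }B,$$
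(T2) there is a smooth closed 2-form $\varpi$ on $M^{2\times2}$, with $|\varpi|\leq\Lambda$, such that for all smooth $y$
$$\varpi(Dy)(\partial_1Dy,\partial_2Dy)\geq\Lambda^{-1}|D^2y|^2-\Lambda|\Div DF(Dy)|^2.$$
By (T1), for every $A_0$ the integrand $F$ differs by a null Lagrangian from one that is $\simeq|A-A_0|^2$. Also the linear map $D^2y\mapsto\Div DF(Dy)$ has a uniformly bounded right inverse. So, at the cost of increasing $\Lambda$, (T2) need only be checked where $\Div DF(Dy)=0$. Minimisers of the functionals below exist by \cite{af}, according to which nonnegative quasiconvex Carath\'eodory integrands of quadratic growth give weakly lower semicontinuous integrals on $W^{1,2}$.

\begin{proposition}\label{tame}
Let $F_\tau$, $0\leq\tau\leq1$, be $\Lambda$-tame, with $F_0$ a quadratic polynomial and $\tau\mapsto D^2F_\tau$ continuous in the uniform norm. Let $\psi(x,y,A)$ be smooth, let each $\psi(x,y,\cdot)$ differ by a constant from some $F_\tau$, and suppose that
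\begin{equation}\label{lip}
|\psi(x,y,A)-\psi(x',y',A)|\leq C(1+|y|+|y'|)(|x-x'|+|y-y'|).
\end{equation}
Then any $y\in W^{1,2}(U,\R^2)$ that minimises $\int_U\psi(x,y,Dy)\dx$ for its own boundary values is smooth in the bounded open set $U$.
\end{proposition}
\begin{proof}
Let $E(\rho)=\fint_{B_\rho}|Dy-(Dy)_{B_\rho}|^2$, where a subscript denotes a mean value. Call $\tau$ {\it good} if, for every $c_1\in C_0^\infty(\R^2,\R^2)$, all minimisers of
\begin{equation}\label{image}
\int_{B_1}\big(F_\tau(Dy)+|c_1(x)-y|^2\big)\dx
\end{equation}
for their own boundary values are smooth in $B_1$. By linear theory $0$ is good.

{\it Step 1.} Let $\tau$ be good and let $y\in W^{1,2}(B_1,\R^2)$ be arbitrary. Let $G$ be the amount by which $\fint_{B_1}F_\tau(Dy)$ exceeds the minimum for the same boundary values. We claim that, with $\sigma,C>0$ depending only on $\Lambda$,
\begin{equation}\label{decay}
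E(\theta)\leq C\theta^{2\sigma}E(1)+C\theta^{-4}G,\qquad 0<\theta\leq\tfrac14.
\end{equation}
Take $G'>G$ and $c_1$ with $\|c_1-y\|_2^2\leq G'$, and let $\tilde y$ minimise \eqref{image} with the boundary values of $y$. Comparison with $y$ gives
$$\|\tilde y-c_1\|_2^2\leq CG',\qquad \|D\tilde y-(Dy)_{B_1}\|_2^2\leq C(E(1)+G').$$
The map $\tilde y$ is smooth and $\Div DF_\tau(D\tilde y)=2(\tilde y-c_1)$. For any $A_1$ the form $\varpi$ has a primitive bounded by $C|A-A_1|$. Multiplying (T2) by the square of a cut-off function and integrating by parts, we get for $\rho\leq\frac12$
$$\int_{B_\rho}|D^2\tilde y|^2\leq C\rho^{-2}\int_{B_{2\rho}\setminus B_\rho}|D\tilde y-A_1|^2+CG'.$$
The Poincar\'e inequality and hole filling yield $\int_{B_{2\theta}}|D^2\tilde y|^2\leq C(\theta^{2\sigma}E(1)+G')$. Hence there is an affine map $l$ with
$$\int_{B_{2\theta}}|y-l|^2\leq C\big(\theta^{4+2\sigma}E(1)+G'\big).$$
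Now compare $y$ with $y-\eta(y-l)$, where $\eta$ is a cut-off function, and use (T1) with $A_0=Dl$. For $\theta\leq\rho<\rho'\leq2\theta$ this gives
$$\int_{B_\rho}|Dy-Dl|^2\leq C\int_{B_{\rho'}\setminus B_\rho}|Dy-Dl|^2+\frac C{(\rho'-\rho)^2}\int_{B_{2\theta}}|y-l|^2+CG.$$
Filling the hole and iterating as in Evans \cite{evans}, we get $\int_{B_\theta}|Dy-Dl|^2\leq C\theta^{-2}\int_{B_{2\theta}}|y-l|^2+CG$. Letting $G'\to G$ proves \eqref{decay}.

{\it Step 2.} We show that the conclusion of the proposition holds if each $D_A^2\psi(x,y,\cdot)$ is uniformly within $\eta_0=\eta_0(\Lambda)$ of $D^2F_\tau$ for some good $\tau$. Let $y$ be a minimiser and $B_\rho=B(x_0,\rho)$ a disc in a fixed compact subset of $U$. Choose such a $\tau$ for the point $(x_0,y_{B_\rho})$, and let $y^*$ minimise $\int_{B_\rho}F_\tau$ with the boundary values of $y$. By (T1), $\fint_{B_\rho}|Dy^*-(Dy)_{B_\rho}|^2\leq CE(\rho)$. We use the minimality of $y$, \eqref{lip}, the Poincar\'e inequality and $y\in L^8_{\rm loc}$ to obtain
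$$\fint_{B_\rho}\big(F_\tau(Dy)-F_\tau(Dy^*)\big)\leq C\eta_0E(\rho)+C'\rho^{-1/4}\big(\rho+\|Dy\|_{L^2(B_\rho)}\big),$$
where $C$ depends only on $\Lambda$. We rescale \eqref{decay} and fix first $\theta$ and then $\eta_0$, so that
$$E(\theta\rho)\leq\theta^\sigma E(\rho)+C'\rho^{-1/4}\big(\rho+\|Dy\|_{L^2(B_\rho)}\big).$$
Iteration gives $E(\rho)\leq C'\rho^{-1/4}$, whence $\|Dy\|_{L^2(B_\rho)}\leq C'\rho^{7/8}$. A second iteration shows that $E(\rho)$ decays like a positive power of $\rho$. So $Dy$ is locally H\"older continuous and $y$ is smooth.

Applied to \eqref{image}, Step 2 shows that all parameters within a fixed distance of a good one are good. So every $\tau$ is good, and Step 2 applies to $\psi$.
\end{proof}

\subsection{Hole filling with an unbounded constant}
\begin{lemma}\label{hole}
On an open subset of $\R^2$ let $\mD\geq1$ and $w\geq1$ be integrable, let $z_\pm\in W^{1,4/3}$, let $Z\in W^{1,1}$ be vector-valued, and let $y$ be an area-preserving homeomorphism with $y,y^{-1}\in W^{1,4}$. Suppose that $w$ is bounded on sets where $Z$ is bounded, that
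$$w\leq C(1+|z_+|+|z_-|),\qquad |\nabla z_+|^2+|\nabla_yz_-|^2\leq Cw\mD,\qquad |\nabla Z|^2\leq Cw^2\mD,$$
and that for every centre and almost every radius $\rho$
\begin{equation}\label{circle}
\rho\int_{\partial B_\rho}\mD\leq c\quad\text{implies}\quad\int_{B_\rho}\mD\leq C\int_{\partial B_\rho}w\int_{\partial B_\rho}\mD.
\end{equation}
Then $Z$ is locally H\"older continuous and belongs to $W^{1,2}_{\rm loc}$.
\end{lemma}
\begin{proof}
About a given point choose a disc $B$ for which $\epsilon=\int_B\mD$ is small and the traces of $z_\pm$ on $\partial B$ are bounded, by $\kappa\geq1$ say. For compactly supported $f$ and $m\geq1$ we have $\|f\|_{2m}\leq C\sqrt m\,\|\nabla f\|_{2m/(m+1)}$, by the value of the best Sobolev constant \cite{talenti}. Apply this to $(|z_+|-\kappa)^+$ on $B$ and to $(|z_-|-\kappa)^+\circ y^{-1}$ on $y(B)$, both extended by zero. Since $y$ preserves area, H\"older's inequality shows that $N_m=\|w\|_{L^m(B)}$ satisfies
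$$N_{2m}\leq C\kappa+C(m\epsilon N_m)^{1/2}\leq N_m+C\kappa+Cm\epsilon.$$
Hence $N_m\leq C\epsilon m$ for large $m$, with $C$ independent of $B$.

For $x\in\frac12B$ let $B^i=B(x,2^{-i})$ and $E_i=\int_{B^i}\mD$. Taking $m=i$ we get $(\fint_{B^i}w^2)^{1/2}\leq C\epsilon i$ for large $i$. Applying \eqref{circle} on a suitable circle in $B^i\setminus B^{i+1}$ gives
$$E_{i+1}\leq C\epsilon i\,(E_i-E_{i+1}).$$
If $\epsilon$ is small enough, it follows that $E_i=O(i^{-6})$ uniformly in $x$. Thus $2^{-i}\fint_{B^i}|\nabla Z|=O(i^{-2})$ is summable, so that $Z$, and hence $w$, is bounded in $\frac12B$. There \eqref{circle} now gives $E_{i+1}\leq C'(E_i-E_{i+1})$. So $E_i$ decays geometrically, and Morrey's lemma completes the proof.
\end{proof}

\section{Approximation by diffeomorphisms}\label{approx}
Let $\bar y$ be a local minimiser and $x_0\notin{\mathcal B}_{\bar y}$. We shrink $\om$, translate, and magnify both configurations by the same factor. We may then suppose that $\bar y$ is a homeomorphism of finite energy, that $\bar y(x_0)=0$, and that $\bar y(\om)$ contains the closure of the unit disc $\DD$. Let $U$ be the Jordan domain $\bar y^{-1}(\DD)$. Maps in $\bar y+W^{1,2}_0(U,\R^2)$ are extended by $\bar y$ outside $U$.

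\subsection{The approximating integrands}
Fix $c_2\in C_0^\infty(\R^2,\R^2)$, equal to the identity on $\DD$, with $|c_2|\leq2$. Let $c_1\in C_0^\infty(\R^2,\R^2)$ with $|c_1|\leq2$, and let $\chi:M^{2\times2}\to[0,1]$ be smooth with compact support in $\{|J-1|<\frac18\}$. Our image term is
$$\Gamma(x,y,A)=\ep\chi(A)|c_1(x)-c_2(y)|^2.$$
The parameters are chosen in the following order: $\chi$ and $c_1$; a small $\ep>0$; a large $L$; a large $n$. Constants $C_L$ may depend on $L$ but not on $n$.

Take $L$ with ${\rm supp}\,\chi\subset\{r<L\}$ and $\mu(L)\leq2\inf_{r\geq L}\mu(r)$. There are arbitrarily large such $L$. Let $T$ be smooth and concave, with $T(r)=r$ for $r\leq L$ and $T$ constant for $r\geq2L$. Put $\mu_L=\mu\circ T$, let $\bar\mu=\mu_L(2L)$, and set
$$W_L(r)=2\int_0^r\mu_L,\qquad R(r)=2\int_r^\infty(\bar\mu-\mu_L).$$
Then $\mu_L\leq C\mu$, so that $W_L\leq CW$.

Fix $h\in C^\infty(\R)$ with $h(1)=h'(1)=0$, $0\leq h''\leq1$, $h''=1$ on $[\frac12,2]$ and $h''=0$ outside $[\frac14,3]$. Then $g:=Jh'-h$ is nondecreasing, $g\geq-\frac12$, and $g=\frac12(J^2-1)$ on $[\frac12,2]$. Fix a cut-off function $\zeta(J)$ with values in $[0,1]$, equal to $1$ for $|J-1|\leq\frac18$ and supported in $|J-1|<\frac14$. Define
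\begin{equation}\label{F}
F=W_L(r)-(1-\zeta)R(r)+nh(J)=2\bar\mu r+\zeta R(r)-R(0)+nh(J).
\end{equation}
Then $DF=\hat\mu(A-\cof A)+p\cof A$, where
$$\hat\mu=\zeta\mu_L+(1-\zeta)\bar\mu\geq\mu_0,\qquad p=nh'+\zeta'R,$$
and $k:=1+2r\hat\mu_r/\hat\mu\in[k_0,k_1]$. From now on $\omega=\hat\mu e$. For large $n$
\begin{equation}\label{lower}
F\geq W_L(r)+\tfrac n2h(J),\qquad \omega\leq C(1+F).
\end{equation}

We next define $m_1,m_2$. Let $\zeta_1(r)\in[0,1]$ be a cut-off function equal to $1$ for $r\leq2L$ and to $0$ for $r\geq3L$, and put $\nu=\zeta\zeta_1\mu_L/\hat\mu$. Then $0\leq1-\nu\leq\min(1,k)$, because $(1-\zeta)\bar\mu\leq\hat\mu k$ and $k=1$ for $r\geq2L$. Let $f_1(r,J),f_2(r,J)$ vanish at $r=0$ and satisfy
$$\partial_rf_1=\hat\mu(k+d_1),\qquad \partial_rf_2=\hat\mu(k+\nu J/s+d_2).$$
Here $d_i=a_i(J)\zeta_2(r/L')/L'$, where $\zeta_2\in C_0^\infty(1,2)$ has integral one and $L'>3L$. The functions $a_i$ are determined by requiring that $f_i=\bar\mu r$ for $r\geq2L'$. They are smooth multiples of $\zeta$ and do not depend on $L'$, so we can fix $L'=L'(L)$ so large that the $d_i$ satisfy the conditions of Lemma \ref{incomp} and $|d_i|\leq k_0/2$. The bounds on $k$ give $f_i\simeq\hat\mu r$. Set
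\begin{equation}\label{m}
m_1=\bar\mu J+ng(J)+J\zeta'R+f_1,\qquad m_2=f_2.
\end{equation}
Outside the compact set $\mK=\{|J-1|\leq\frac14,\ r\leq2L'\}$ we have $\Gamma=0$, and $F=\bar\mu e+nh(J)$ up to a null Lagrangian, and $m_1,m_2$ are those of Lemma \ref{neo}.

\begin{lemma}\label{pointwise}
The following hold if $\ep\leq\ep_0(\chi,c_1)$ and $n\geq n_0(\chi,L)$.

{\rm (i)} For any smooth $y$, at points where $Dy\in\mK$,
$$Q\geq c|D^2y|^2-C|\Div DF(Dy)|^2.$$
The constants depend on $L$, and the same ones serve if $\zeta$ is replaced by $\tau\zeta$, $0\leq\tau\leq1$. For $\tau=1$ and $Dy\in{\rm supp}\,\chi$ they can be chosen to depend only on $\chi$ and $W$.

{\rm (ii)} Let $y$ be a smooth solution of the Euler--Lagrange system of $F+\Gamma$ with $J>0$, and put $\mD=1+Q$. Then $\mD\geq\frac12$, \eqref{I1} holds everywhere, and \eqref{I2}, \eqref{I3} hold where $\frac12\leq J\leq2$, with $\mu=\hat\mu$ and constants depending only on $W$.
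\end{lemma}
\begin{proof}
Outside $\mK$ part (ii) is Lemma \ref{neo}. On $\mK$ treat $\Xi=(D^2y,\nabla p)$ as an independent variable. Then $\Div DF(Dy)$, $\nabla m_1$ and $\nabla m_2$ are linear in $\Xi$ with coefficients independent of $n$. They agree with the expressions in \eqref{ELa} and \eqref{gradm} up to multiples of $\nabla J$.

After squaring where necessary, \eqref{I1}--\eqref{I3} are inequalities between quadratic forms in $\Xi$ whose coefficients are continuous on $\mK$. By Lemma \ref{incomp} they hold on the subspace $\{\nabla J=0,\ \Div DF(Dy)=0\}$. This includes $r=0$, since the subspace depends continuously on $A$. On it $D^2y$ determines $\nabla p$, so $Q$ is positive definite by \eqref{I2}. Increasing $C$ by one therefore makes all the inequalities strict there. By compactness they, and the inequality $Q\geq0$, hold for arbitrary $\Xi$ with a margin of
$$c'|\Xi|^2-C'|\Div DF(Dy)|^2-C_L|\nabla J|^2.$$
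On ${\rm supp}\,\chi$ only the multiples of $\nabla J$ depend on $L$, so there $c',C'$ can be taken independent of $L$.

Since $n\nabla J=\nabla p-\nabla(\zeta'R)$ on $\mK$, the last term is absorbed for large $n$. The argument is uniform in $\tau$, and this proves (i). In (ii), $\Div DF(Dy)$ vanishes unless $Dy\in{\rm supp}\,\chi$, where it is at most $C(\chi,c_1)\ep(1+|D^2y|)$. So for small $\ep$ the margin is bounded below by an arbitrarily small negative constant, which is covered by the $1$ in $\mD$.
\end{proof}

\subsection{Existence of smooth solutions}
We will pass to limits using the following consequence of Egorov's theorem. Suppose $\Xi_i\rightharpoonup\Xi$ in $L^q$ for some $q>1$, $a_i\to a$ a.e., and $a_i\Xi_i$ is bounded in $L^{q_1}$ with $1<q_1<\infty$. Then
\begin{equation}\label{egorov}
a_i\Xi_i\rightharpoonup a\Xi\quad\text{in }L^{q_1}.
\end{equation}

\begin{proposition}\label{exist}
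There is a solution $y\in\bar y+W^{1,2}_0(U,\R^2)$ of the Euler--Lagrange system of $F+\Gamma$ that is smooth in $U$ and satisfies
\begin{equation}\label{compare}
\int_U\big(F(Dy)+\Gamma(x,y,Dy)\big)\dx\leq\int_U\big(F(D\bar y)+\Gamma(x,\bar y,D\bar y)\big)\dx.
\end{equation}
\end{proposition}
\begin{proof}
In this proof constants may depend on all the parameters chosen so far. Let $\hat h(J)=n(h(J)-h(0)-h'(0)J)$, and with $\ell=1+\delta e$ put
$$F^\delta=\bar\mu e+\ell\hat h(J/\ell)+\zeta(J)R(r).$$
Then $F^0-F$ is a null Lagrangian. For $F^\delta$ we take as $m_1,m_2$ the functions of Lemma \ref{persp} for $\hat h/\bar\mu$, multiplied by $\bar\mu$, plus the respective corrections $J\zeta'R+f_1-\bar\mu r$ and $f_2-\bar\mu r$. These corrections are supported in $\mK$. For $\delta=0$ we recover \eqref{m}, apart from a constant in $m_1$ that does not affect $Q$.

Join $\bar\mu e$ to $F^\delta+16\ep\chi$ by a path of three segments, switching on first $\hat h$, then $\zeta$, and then $16\ep\chi$. We claim that for small $\delta>0$ the integrands on this path are $\Lambda(\delta)$-tame.

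For (T1), regard those on the first two segments as functions of $(v,J)\in\R^3$, with $e=2|v|^2+J$ and the term in $\hat h$ equal to zero for $J\leq0$. The function $\ell\hat h(J/\ell)$ is convex in $(\ell,J)$ and has bounded $\ell$-derivative, so it becomes convex in $(v,J)$ on adding $C\delta|v|^2$. On the second segment, for $\delta=0$, the Hessian in $v$ has eigenvalues $4\hat\mu$ and $4\hat\mu k$, while $\hat h''=n$ on the support of $\zeta$. So for large $n$ and small $\delta$ the integrands remain convex in $(v,J)$ after subtracting $\mu_0k_0|v|^2$. Their $J$-derivatives are bounded, and $|v|^2=\frac14|A|^2-\frac12\det A$. This gives (T1), which persists on the third segment if $\ep$ is small in terms of $\chi$.

Condition (T2), with $\varpi={\rm d}\alpha$, follows from \eqref{Qdelta} on the first segment, and on the other two outside $\mK$. On $\mK$ it follows from Lemma \ref{pointwise}(i) and continuity in $\delta$.

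By Proposition \ref{tame}, a minimiser $y^\delta$ of $\int_U(F^\delta+\Gamma)$ in $\bar y+W^{1,2}_0$ is smooth. The $y^\delta$ are bounded in $W^{1,2}$. By the same two lemmas they satisfy, uniformly in $\delta$,
\begin{equation}\label{divdelta}
\Div X\geq c\Big(\mD+\frac{|X|^2}{1+e}\Big)-C,\qquad\text{where here }\ \mD:=1+\frac{|D^2y|^2+|\nabla z_+|^2}{1+e}.
\end{equation}
Testing with the square of a cut-off function bounds $\mD$ and $|X|^2/(1+e)$ in $L^1_{\rm loc}$. Since $z_++C\simeq1+e$, the functions $(z_++C)^{1/2}$ are bounded in $W^{1,2}_{\rm loc}$, and so $e$ is bounded in every $L^m_{\rm loc}$, $m<\infty$. Thus $D^2y^\delta$, $\nabla z_+$ and $X$ are bounded in $L^{3/2}_{\rm loc}$.

Along a subsequence $y^\delta\rightharpoonup y$ and $Dy^\delta\to Dy$ a.e.\ as $\delta\to0$. The limit solves the Euler--Lagrange system weakly, and satisfies \eqref{compare} by Fatou's lemma. By \eqref{egorov} and lower semicontinuity of the $L^2$ norm, $\Div X\geq c\mD-C$ for $y$ in the sense of distributions. As ${\rm d}\alpha$ is bounded, on almost every circle about a given centre the flux of $X$ is at most
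$$C\Big(\int_{\partial B_\rho}|D^2y|\Big)^2\leq C\int_{\partial B_\rho}(1+e)\int_{\partial B_\rho}\mD.$$
So Lemma \ref{hole} applies with $w=1+e$, $Z=Dy$, with $0$ in place of $z_-$, and with the identity as the homeomorphism. Hence $Dy$ is locally H\"older continuous and $y$ is smooth.
\end{proof}

\subsection{Invertibility}
We now use Kneser's argument for harmonic maps onto convex sets (see \cite{duren}). The idea of working on the preimage of a convex set comes from Iwaniec, Kovalev \& Onninen \cite{iko}.

\begin{lemma}\label{rkc}
The map $y$ of Proposition \ref{exist} is a diffeomorphism of $U$ onto $\DD$, with $J>0$.
\end{lemma}
\begin{proof}
Let $f=\xi\cdot y$ with $|\xi|=1$. Near a critical point of $f$ we have $J<\frac14$, so there the system reduces to $\Delta y=0$. The set of points near which $f$ is constant is therefore open and closed in $U$. It is empty, since $\int_UJ\dx=|\DD|\neq0$. So $f$ has no local extrema.

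We next check that $y$ is continuous on $\bar U$ and equal to $\bar y$ on $\partial U$. Small circles centred on $\partial U$ meet the complement of $U$. Approximating $y-\bar y$ by maps in $C_0^\infty(U,\R^2)$, we see that for a given centre on $\partial U$ and almost every small $\rho$
$$\sup_{U\cap\partial B_\rho}|y-\bar y|^2\leq2\pi\rho\int_{\partial B_\rho}|Dy-D\bar y|^2.$$
So for any $\eta>0$ we can cover $\partial U$ by finitely many arbitrarily small open discs such that $|y-\bar y|<\eta$ on their boundaries in $U$. Let $B$ be a small disc of this kind about a given boundary point. Remove from $\bar B\cap\bar U$ a much finer cover, and apply the maximum principle to $f$ on the remaining compact subset of $U$. This gives $f\leq\max_{\bar B}\xi\cdot\bar y+\eta$ in $B\cap U$ for every $\xi$, as required. It follows also that $y(U)\subset\DD$.

Suppose that $f$ has a critical point, with value $t\in(-1,1)$. Each component of $\{f>t\}$ in $\bar U$ meets $\partial U$, and $\{f>t\}\cap\partial U$ is an arc. So $\{f>t\}$ is connected, and likewise $\{f<t\}$. But $f$ is harmonic near the critical point, so these sets occupy at least four alternating sectors there. This contradicts the Jordan curve theorem. Hence $J\neq0$, and $J>0$ since its integral is positive. Finally, a proper local diffeomorphism of a domain into $\DD$ is a covering map, and so is a diffeomorphism.
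\end{proof}

\section{Estimates in the two configurations}\label{two}
Let $y$ be as in Proposition \ref{exist}, let $m_1,m_2$ be given by \eqref{m}, and put $\mD=1+Q$ and $U_t=\{x\in U:|y(x)|<t\}$. In this section $c,C$ are independent of $\chi,c_1,\ep,L,n$. By \eqref{lower} and \eqref{compare},
\begin{equation}\label{bound}
\int_U\big(e+\omega+nh(J)\big)\dx\leq C.
\end{equation}
So by \eqref{modulus} the maps $y$ are equicontinuous on $\bar U$, and $U_{1/2}$ contains a disc of fixed radius. Let $\bar z$ be a median of $z_-$ on this disc. By \eqref{bound}, $|\bar z|\leq n/100$ for large $n$. Write $\tilde z_\pm=z_\pm-\bar z$.

\begin{proposition}\label{estimate}
For each $t<1$ there is $C(t)$ such that
$$\int_{U_t}\big(\mD+\omega^2+\tilde z_+^2+\tilde z_-^2\big)\dx\leq C(t),$$
and such that $\frac12\leq J\leq2$ in $U_t$ if $n\geq C(t)$.
\end{proposition}
\begin{proof}
We first record some consequences of \eqref{m} for large $n$. We have $z_+-z_-\simeq\hat\mu r$. On $\mK$, $|z_\pm|<n/3$. If $|z_-|\leq n/3$ then $\frac12\leq J\leq2$. If $|J-1|\geq\frac18$ then $|\tilde z_-|\geq n/12$. Finally $\omega\leq z_++n$ everywhere, and
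\begin{equation}\label{omega}
\omega\leq C(1+|\tilde z_+|+|\tilde z_-|)\quad\text{where }\tfrac12\leq J\leq2.
\end{equation}

Let $\mM(t)=1+\int_{U_t}\omega^2$, which is finite for $t<1$. Fix $\frac12\leq t<t+5d<1$ and write $\mM=\mM(t+5d)$. By \eqref{modulus} there is $\rho=\exp(-C/d^2)\leq d$ such that $y$ oscillates by less than $d$ on discs of radius $\rho$ centred in $U$.

{\it Step 1: the pressure.} The energy-momentum identity for $\psi=F+\Gamma$ is
$$\Div(A^TD_A\psi-\psi\1)=-\partial_x\psi.$$
For small $\ep$ the terms coming from $\Gamma$ are bounded by $1$. By \eqref{F} and \eqref{m},
$$A^TDF-F\1-(z_--\bar\mu)\1=\hat\mu(A^TA-J\1)+\big((1-\zeta)R-W_L-\bar\mu(J-1)+f_2-f_1\big)\1.$$
The right-hand side is bounded by $C\omega+C_L\min(1,|J-1|)$, and so by $C\omega+(nh)^{1/2}$ for large $n$. We use the inequality $\|f-f_B\|_{L^2(B)}\leq C\|\nabla f\|_{H^{-1}(B)}$ of Ne\v cas \cite{necas}, in which $C$ is the same for all discs $B$. It gives $\|z_--(z_-)_B\|_{L^2(B)}\leq C\mM^{1/2}$ for discs $B$ of radius $\rho$ centred in $U_{t+4d}$. This set is connected, and is covered by at most $C\rho^{-2}$ discs of radius $\rho/2$ centred in it. Chaining the mean values, and recalling the choice of $\bar z$, we get
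\begin{equation}\label{step1}
\int_{U_{t+4d}}(\tilde z_+^2+\tilde z_-^2)\dx\leq\rho^{-C}\mM.
\end{equation}

{\it Step 2: second derivatives.} By Lemma \ref{rkc}, $s>0$ throughout $U$. Hence
$$\tilde X:=X-\bar zP/s=\tilde z_-P/s+2m_2V_+$$
also has divergence $Q$. This is where injectivity is needed. By \eqref{I1}, $|A\tilde X|\leq C(\omega+|\tilde z_-|)\mD^{1/2}$. We test with $\eta(y(x))^2$, where $\eta$ is a cut-off function in the deformed configuration, to obtain
\begin{equation}\label{step2}
\int_{U_{t+3d}}\mD\dx\leq\rho^{-C}\mM.
\end{equation}

{\it Step 3: good circles.} The use of well chosen circles together with a maximum principle follows a familiar pattern (compare \cite{bs}). By \eqref{I1}, \eqref{bound} and \eqref{step2}, $\int_{U_{t+3d}}|\nabla z_+|\dx\leq\rho^{-C}\mM^{1/2}$. The function $f=\min((-\tilde z_-)^+,n/50)$ vanishes where $J>2$, and its gradient vanishes a.e.\ where $J<\frac12$. So by \eqref{I2} and \eqref{step1}, the norm of $f\circ y^{-1}$ in $W^{1,1}(\{|y|<t+3d\})$ obeys a bound of the same form. Restricting to circles, we find a number $\kappa=\rho^{-C}\mM^{1/2}$ such that\smallskip

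(a) each point of $U_{t+2d}$ is the centre of a disc $B$, of radius between $\rho/2$ and $\rho$, with $\tilde z_+\leq\kappa$ on $\partial B$;

(b) $f\leq\kappa$ on $\partial U_{t'}$ for some $t'\in(t+d,t+2d)$.\smallskip

\noindent Lemma \ref{neo}(ii) applies wherever $z_+>n/3$ or $z_-<-n/3$, and there $z_-$ is a strictly increasing function of $J$. By (a), therefore, $z_+\leq\max(n/3,\bar z+\kappa)$ in $U_{t+2d}$.

If $\kappa\geq n/100$, it follows that $\omega\leq C\kappa$ in $U_t$, and so $\mM(t)\leq C\kappa$ by \eqref{bound}.

Suppose instead that $\kappa<n/100$. Then (b) gives $\tilde z_-\geq-\kappa$ on $\partial U_{t'}$. Hence $-n/3\leq z_-\leq z_+\leq n/3$, and $\frac12\leq J\leq2$, throughout $U_{t'}$.

{\it Step 4: a gain above the level $\kappa$.} We continue with the second case. Let $B$ be a disc as in (a) with centre in $U_t$, so that $B\subset U_{t'}$. Choose a smooth convex $\Psi$ with $\Psi=0$ on $(-\infty,\kappa]$, $\Psi'=1$ on $[2\kappa,\infty)$ and $\Psi''\leq2/\kappa$. The field $\Psi(\tilde z_+)V_++\Psi(\tilde z_-)V_-$ is smooth, because $m_2/r$ is, and it vanishes on $\partial B$. Integrating its divergence gives
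\begin{equation}\label{weighted}
\int_B\big(\Psi'(\tilde z_-)Q+H\,r\nabla z_+\cdot V_+\big)\dx=0,\qquad H:=\frac{\Psi'(\tilde z_+)-\Psi'(\tilde z_-)}r\geq0,
\end{equation}
where $H$ is extended continuously to $r=0$.

We claim that $\hat\mu\leq C(1+r)^{k_1}$ wherever $H\neq0$. If $|J-1|\leq\frac18$ this follows from (H3). Otherwise $|\tilde z_-|\geq n/12$, while $[\tilde z_-,\tilde z_+]$ meets $[-2\kappa,2\kappa]$. So $z_+-z_-\geq n/20$, and $r\geq n/C_L\geq\hat\mu$ for large $n$. As $k_1\geq1$, this proves the claim. Consequently
$$e^{3/4}H\leq C(1+r)^{3/4}\min\Big(\frac1r,\frac{(1+r)^{k_1}}\kappa\Big)\leq C\kappa^{-2\sigma},\qquad \sigma=\frac1{8(k_1+1)}.$$
Inserting \eqref{I1} and \eqref{I3} in \eqref{weighted}, we get
$$\int_{B\cap\{\tilde z_+>2\kappa\}}\frac{|\nabla z_+|^2}\omega\dx\leq C+C\kappa^{-2\sigma}\int_B\mD\dx\leq\rho^{-C}\mM^{1-\sigma}.$$
By \eqref{bound} and the embedding $W^{1,1}_0\subset L^2$, the integral $\int_B((\tilde z_+-2\kappa)^+)^2\dx$ satisfies a bound of the same form. So does the integral over $U_t$, which is covered by $C\rho^{-2}$ such discs.

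We now repeat the argument with the configurations interchanged. Replace $B$ by $U_{t'}$, and $\Psi(z)$ by $\Psi_*(z)=-\Psi(-z)$. The divergence is then
$$\Psi_*'(\tilde z_+)Q+\big(\Psi_*'(\tilde z_-)-\Psi_*'(\tilde z_+)\big)\nabla z_-\cdot V_-.$$
We use \eqref{I2}, the second inequality of \eqref{I3}, and the Sobolev inequality on the disc $\{|y|<t'\}$. Since $J\simeq1$, this gives $\int_{U_{t'}}((-\tilde z_--2\kappa)^+)^2\dx\leq\rho^{-C}\mM^{1-\sigma}$.

{\it Step 5: iteration.} By \eqref{omega} and $z_-\leq z_+$, in the second case
$$\omega^2\leq C\kappa\omega+C\big((\tilde z_+-2\kappa)^+\big)^2+C\big((-\tilde z_--2\kappa)^+\big)^2\quad\text{in }U_t.$$
So in both cases
$$\log\mM(t)\leq Cd^{-2}+(1-\sigma)\log\mM(t+5d).$$
We iterate this with $d_i=(1-t)/(10i^2)$, $i\geq1$. The radii converge to a number less than $1$, so $\mM$ stays bounded along them, and $\sum_ii^4(1-\sigma)^i<\infty$. Hence $\mM(t)\leq C(t)$ for every $t<1$. Now \eqref{step1} and \eqref{step2} give the stated bound. Moreover $\kappa\leq C(t)$ for $d=(1-t)/10$, so for large $n$ it is the second case that occurs.
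\end{proof}

\section{Proof of the regularity theorem}\label{conclusion}
We first show that the image term selects $\bar y$.

\begin{lemma}\label{select}
There is a sequence of maps $y^{(i)}$ as in Proposition \ref{exist}, with $L\to\infty$, $\bar\mu/n\to0$ and $\Gamma\to0$ in $C^2$, that converges uniformly to $\bar y$.
\end{lemma}
\begin{proof}
Given $N\geq1$, choose $c_1$ with $|c_1-\bar y|\leq1/N$ in $U$, and $\chi$ equal to $1$ on $\{A\in SL(2):|A|\leq N\}$. Fix a sufficiently small $\ep>0$, with $\|\Gamma\|_{C^2}\leq1/N$, and let $L\to\infty$ with $n=n(L)$ sufficiently large. A subsequence of the corresponding maps $y$ converges to some $y_*$, uniformly and weakly in $W^{1,2}$.

By \eqref{bound}, $J\to1$ in $L^1(U)$. So $\det Dy_*=1$ a.e.\ and $|U_t|\to\pi t^2$, and hence $y_*^{-1}(\DD)$ has full measure in $U$. By Proposition \ref{estimate} and \eqref{I2}, $D^2y$ is bounded in $L^{4/3}$ on compact subsets of $y_*^{-1}(\DD)$. We may therefore assume that $Dy\to Dy_*$ a.e.\ in $U$.

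In \eqref{compare} we use \eqref{lower} and Fatou's lemma on the left, and dominated convergence on the right. This gives
$$\int_UW(Dy_*)\dx+\ep\int_U\chi(Dy_*)|c_1-y_*|^2\dx\leq\int_UW(D\bar y)\dx+\ep|U|N^{-2}.$$
Since $\bar y$ is a local minimiser, $\int_U\chi(Dy_*)|c_1-y_*|^2\dx\leq|U|N^{-2}$. The set where $|Dy_*|>N$ has measure at most $CN^{-2}$. Thus $\|y_*-\bar y\|_2\leq C/N$. A diagonal sequence converges to $\bar y$ in $L^2$, and uniformly by equicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $B$ be a small disc centred at $x_0$. For large $i$ it lies in the set $U_{1/2}$ of $y^{(i)}$, where $\frac12\leq J\leq2$. By Proposition \ref{estimate}, \eqref{I1} and \eqref{I2}, the functions $\tilde z_+$ are bounded in $W^{1,4/3}(B)$, and the functions $\tilde z_-\circ(y^{(i)})^{-1}$ are bounded in $W^{1,4/3}(\frac12\DD)$. So $\tilde z_\pm$ are bounded in $L^4(B)$, and so is $\omega$ by \eqref{omega}. It follows that $D^2y^{(i)}$, $\nabla\tilde z_\pm$ and $\tilde X$ are bounded in $L^{4/3}(B)$.

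For a subsequence $Dy^{(i)}\to D\bar y$, and $\tilde z_\pm$ converge, a.e.\ in $B$. At almost every point, eventually $|J-1|<\frac18$ and $r<L$, and there $\nabla(m_1-f_1)=(J+\bar\mu/n)\nabla p$.

From now on all symbols refer to $\bar y$. In particular $z_\pm=m_1\pm m_2$ are the limits of $\tilde z_\pm$, $m_2=f_2(r)$, and $p:=m_1-f_1(r)$, where $f_1'=\mu k$ and $f_2'=\mu k+\mu/(1+r)$. By \eqref{egorov} and lower semicontinuity of the $L^2$ norm, \eqref{ELa} holds a.e., and in the sense of distributions
\begin{equation}\label{limit}
\Div X\geq c\mD-C,\qquad \mD:=1+\frac{|\nabla z_+|^2+|\nabla_yz_-|^2}\omega+\frac{\mu|D^2\bar y|^2}e\in L^1(B).
\end{equation}

We apply Lemma \ref{hole} with $w=\omega/\mu_0$ and $Z=(D\bar y,m_1)$. We have $D\bar y\in L^8$, and the same is true of the gradient of the inverse, since $|A^{-1}|=|A|$ on $SL(2)$. Also $|\nabla m_1|^2\leq Ce\omega\mD$. So only \eqref{circle} remains to be checked.

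Take a circle on which $Z$ is absolutely continuous and $\Theta:=\rho\int_{\partial B_\rho}\mD$ is small. Since $|\nabla\log e|\leq C\mD^{1/2}$, the functions $e$ and $\mu$ are comparable on it to constants $e_*$ and $\mu_*$. Integrating along the circle,
$$\int|{\rm d}m_1|\leq Ce_*(\mu_*\Theta)^{1/2},\qquad \int|{\rm d}\arg u|\leq C(\Theta/\mu_*)^{1/2},\qquad \int|{\rm d}v|\leq C(e_*\Theta/\mu_*)^{1/2}.$$
The second bound shows that $\arg u$ is single-valued on the circle, so that $|\int m_1\,{\rm d}\arg u|\leq Ce_*\Theta$. The form $m_2\,{\rm d}\arg v$ is smooth in the $v$-plane, and its exterior derivative is $2f_2'(r)$ times the area form. By the third bound $f_2'\leq C\mu_*$ on the convex hull of the curve traced by $v$. Hence
$$\Big|\int m_2\,{\rm d}\arg v\Big|\leq C\mu_*\Big(\int|{\rm d}v|\Big)^2\leq Ce_*\Theta.$$
By \eqref{alpha} the flux of $X$ is at most $Ce_*\Theta$. As $e\leq w$, \eqref{limit} gives \eqref{circle}.

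Thus $Z_1=(A,p)$ is H\"older continuous and of class $W^{1,2}$ near $x_0$. The equations ${\rm curl}\,A=0$, $\nabla\det A=0$ and \eqref{ELa} form a first order system ${\mathcal L}(Z_1)\nabla Z_1=0$ with smooth coefficients. Its symbol is injective. Indeed $Q$ is positive definite on the kernel of ${\mathcal L}(Z_1)$ by Lemma \ref{incomp}, while it vanishes when $\nabla Z_1$ has rank one, being the value of a 2-form on $(\partial_1Z_1,\partial_2Z_1)$. So $\Div({\mathcal L}^T{\mathcal L}\,\nabla Z_1)=0$ is a strongly elliptic system, and $Z_1$ is smooth near $x_0$.

This proves that $\bar y$ is smooth off its branch set and that \eqref{EL} holds locally there. Returning to the original $\om$, the local pressures have a common gradient $b$, and it remains to see that $b$ has a global potential. Let $\xi$ be a smooth divergence-free field with compact support in $\om\setminus{\mathcal B}_{\bar y}$. Composing $\bar y$ with the flow of $\xi$ gives admissible variations. By \eqref{EL} the vanishing of the first variation reads $\int b\cdot\xi\dx=0$, and so $b$ is a gradient.

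Finally, an open map that is one-to-one a.e.\ and satisfies the area formula is injective. In that case ${\mathcal B}_{\bar y}$ is empty, and $\bar y$ is a diffeomorphism by the inverse function theorem.
\end{proof}

\section{Remarks on branch points and boundary conditions}\label{remarks}
Branch points do occur. Let $\om$ be the unit disc, and take the boundary values of the double covering $x\mapsto x^2/(\sqrt2|x|)$, written in complex notation (see Bevan \cite{bevan}). A minimiser is open, and is continuous up to the boundary by the argument of Lemma \ref{rkc}. It is therefore a proper map of degree two onto a disc. Such a map cannot be a covering, and so it has a branch point.

Only compactly supported variations were used. Theorem \ref{main} therefore applies to mixed displacement-traction problems without body forces, and to problems in which the boundary is free to slide, as in \cite{bh}. We have not addressed regularity up to the boundary, or the behaviour of a minimiser at a branch point. Isotropy and the dimension enter essentially through \eqref{flux}, and (H2) is needed for the topological results quoted in Section \ref{model}.

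\end{document}
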